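\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref,sectsty}
\allsectionsfont{\centering}
\setlist[enumerate]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf G}\newcommand{\bK}{\mathbf K}\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}\newcommand{\bP}{\mathbf P}\newcommand{\bV}{\mathbf V}
\newcommand{\bT}{\mathbf T}\newcommand{\bB}{\mathbf B}\newcommand{\bS}{\mathbf S}
\newcommand{\nor}{\mathbf N}\newcommand{\cen}{\mathbf C}\newcommand{\zen}{\mathbf Z}
\newcommand{\cH}{\mathcal H}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
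\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cV}{\mathcal V}\newcommand{\cZ}{\mathcal Z}
\newcommand{\ft}{\mathfrak t}\newcommand{\fz}{\mathfrak z}
\newcommand{\fO}{\mathfrak O}\newcommand{\fA}{\mathfrak A}\newcommand{\fT}{\mathfrak T}
\newcommand{\CC}{\mathbb C}\newcommand{\KK}{\mathbb K}
\newcommand{\Ql}{\mathbb Q_\ell}\newcommand{\Zl}{\mathbb Z_\ell}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\bl}{bl}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rot}{rot}

\title{\bf The inductive condition for Dade's Conjecture\\ in non-defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

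\begin{document}
\maketitle

\begin{abstract}
We prove Sp\"ath's Character Triple Conjecture for all $\ell$-blocks of the quasi-simple finite reductive groups of simply connected type, with respect to all their automorphisms, when $\ell$ is an odd good non-defining prime that does not divide the order of the centre (and $\ell\neq 3$ in type ${}^3\mathbf D_4$). When the Schur multiplier is not exceptional, this gives the inductive condition for Dade's Conjecture, and we also obtain the inductive Galois--McKay condition at every non-defining prime $\ell\geq 5$. Both results come from one construction: the cuspidal part of the cohomology of a suitable Deligne--Lusztig variety attached to an $e$-split Levi subgroup carries an action of the normaliser of that subgroup, defined over $\Ql$ and compatible with automorphisms, defects and blocks. The proof uses neither the Jordan decomposition of characters nor the classification of unipotent characters.
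\end{abstract}

\section*{Introduction}

Dade's Conjecture \cite{Dad92}, \cite{Dad94} expresses the number of irreducible characters of a given defect in an $\ell$-block of a finite group as an alternating sum over chains of $\ell$-subgroups. Among its consequences, the McKay Conjecture is now a theorem \cite{CS26} and a proof of the blockwise Alperin Weight Conjecture has been announced \cite{OAI26}, but Dade's Conjecture itself is open. Sp\"ath \cite{Spa17} reduced it to an inductive condition on quasi-simple groups, formulated through her Character Triple Conjecture. For groups of Lie type in non-defining characteristic, Rossi \cite{RosA} proposed to verify this condition by means of generalised Harish-Chandra theory. In \cite{Ros23} he showed that the chains of the Brown complex can be replaced by chains of $e$-split Levi subgroups. It remains to compare the characters of the stabilisers of these chains in a way that respects automorphisms, Clifford theory and blocks. This is what we do here.

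In this introduction $\bG$ is a simple algebraic group of simply connected type in characteristic $p$, and $F$ is a Frobenius endomorphism defining an $\mathbb F_q$-structure such that $G:=\bG^F$ is quasi-simple. We set $X:=G\rtimes\Aut(G)$, fix an odd prime $\ell\neq p$, and write $e$ for the order of $q$ modulo $\ell$.

\begin{theoA}\label{thm:A}
Suppose that $\ell$ is good for $\bG$ and does not divide $|\zen(G)|$, and that $\ell\neq 3$ if $G$ has type ${}^3\mathbf D_4$. Then the Character Triple Conjecture holds, with respect to $G\unlhd X$, for every $\ell$-block of $G$ with non-trivial defect and every non-negative integer $d$. The bijections can be chosen to commute with $\Gal(\Qlb/\Ql)$. In particular, if $G$ is the universal covering group of $G/\zen(G)$, then the inductive condition for Dade's Conjecture holds for $G$ and $\ell$.
\end{theoA}

By \cite[Theorem E]{Ros23} this also proves \cite[Conjecture C]{RosA} for these blocks. To our knowledge, in non-defining characteristic the inductive condition was previously available in the literature only for special families, such as blocks with cyclic defect groups \cite{Spa17}. A version for unipotent characters was proved in types $\mathbf A$, $\mathbf B$ and $\mathbf C$ in \cite{RosC}, and the general case was reduced in \cite{RosB} to extendibility conditions for characters of $e$-split Levi subgroups. We do not need those conditions, because we compare the global and local obstructions to extendibility without computing either.

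Our second theorem concerns Navarro's Galois refinement of the McKay Conjecture \cite{Nav04}, which was reduced to simple groups by Navarro, Sp\"ath and Vallejo \cite{NSV20}. Their inductive condition is known for the prime $2$ \cite{RSF25} and in defining characteristic \cite{Ruh21}, \cite{Joh22}. The main remaining case is that of odd non-defining primes. Here we can also allow bad primes and primes dividing the order of the centre.

\begin{theoA}\label{thm:B}
Suppose that $G$ is the universal covering group of $G/\zen(G)$ and that $\ell$ divides $|G|$, with $\ell\neq3$ if $\bG$ has type $\mathbf A_2$ or $\mathbf G_2$. Then $G/\zen(G)$ satisfies the inductive Galois--McKay condition for $\ell$.
\end{theoA}

Forgetting the Galois action, this gives a uniform proof, for these groups and primes, of the inductive McKay condition, whose type-by-type verification was completed in \cite{CS26}.

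Both theorems follow from a result on the Deligne--Lusztig varieties considered by Brou\'e--Michel \cite{BM97} and Digne--Michel \cite{DM14}. We call the corresponding parabolic subgroups \emph{periodic}, and we call an irreducible character \emph{cuspidal} if it occurs in the cohomology attached to no proper periodic parabolic subgroup (see Section \ref{sec:periodic}). Let $\bL\leq\bK$ be $e$-split Levi subgroups of $\bG$, with groups of rational points $L\leq K$. Let $Y$ be the variety attached to a periodic parabolic subgroup of $\bK$ with Levi complement $\bL$, and let $\varepsilon\in\Ql L$ be the sum of the central idempotents of the cuspidal characters. For $K\leq J\leq\nor_X(\bK)$ set
\[\cV_J:=\Ql J\otimes_{\Ql K}H_c^*(Y,\Ql)\varepsilon .\]

\begin{theoA}\label{thm:C}
Suppose that $\ell$ is as in Theorem \ref{thm:A}, or that $\bL$ is a minimal $e$-split Levi subgroup. Then the right action of $L$ on $\cV_J$ extends, compatibly for all $J$, to an action of $\nor_J(\bL)$ commuting with $J$ and with the following properties.
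\begin{enumerate}
\item The action induces an isomorphism $\Ql\nor_J(\bL)\varepsilon\simeq\End_{\Ql J}(\cV_J)^{\rm op}$. Thus $\Omega_J(\psi):=\cV_J\otimes_{\nor_J(\bL)}\psi$ defines a bijection from the irreducible characters of $\nor_J(\bL)$ lying above cuspidal characters of $L$ onto the irreducible constituents of $\cV_J$.
\item If $\chi=\Omega_J(\psi)$, then the quotient of $|J|/\chi(1)$ by $|\nor_J(\bL)|/\psi(1)$ is congruent to $\pm1$ modulo $\ell$. In particular, $\chi$ and $\psi$ have the same $\ell$-defect.
\item If $\chi=\Omega_J(\psi)$, then $\bl(\psi)^J=\bl(\chi)$.
\end{enumerate}
\end{theoA}

The prime $\ell$ may divide the order of the relative Weyl group, and there is no restriction on defect groups. The proof has three steps.

First, we bound the dimension of $\End_K(\cV_K)$ by constructing semiorthogonal decompositions of the Hecke category whose factors are permuted by a twisted Frobenius functor. The idea of attaching mutations to the motion of critical values comes from the theory of Stokes matrices and Lefschetz fibrations \cite{Dub98}, \cite{Sei08}. The passage to Deligne--Lusztig cohomology is a categorical trace of Frobenius, as in \cite{Ete24}. This step is closely related to the disjointness conjecture of \cite{BM97} and \cite{DM14}, for which we refer to the recent work of Eteve \cite{Ete26}. We do not use that paper, and we prove the statement we need, for two Levi subgroups and arbitrary cuspidal coefficients.

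Second, a fixed point congruence in the spirit of \cite{Ric94} shows that the braid operators of \cite{BM97} and \cite{DM14} span this algebra, and that pure braids act trivially modulo $\ell$. Third, we deform the action of the braid group into an action of the normaliser by interpolating the powers of a Galois automorphism of the pro-$\ell$ pure braid group. This adapts Drinfeld's construction of associators \cite{Dri90}, with estimates of the kind used by Litt \cite{Lit18}. The final deduction of Theorem \ref{thm:A}, by adding or removing the last term of a chain, follows the strategy of \cite{RosA}.

We do not treat the prime $2$, the Suzuki and Ree groups, or exceptional covering groups. Theorem \ref{thm:A} also leaves open the bad primes and those dividing $|\zen(G)|$. In particular, we do not claim either conjecture for all finite groups.

Section \ref{sec:background} fixes notation and collects background results. In Section \ref{sec:bases} we construct the semiorthogonal decompositions, and in Section \ref{sec:mackey} we deduce an inequality of Mackey type. Theorem \ref{thm:C} is proved in Section \ref{sec:normaliser}, and Theorems \ref{thm:A} and \ref{thm:B} in Section \ref{sec:conjectures}.

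\section{Background material}\label{sec:background}

Until the end of Section \ref{sec:mackey}, except in Section \ref{sec:centralisers}, the pair $(\bG,F)$ is any finite reductive group and $e$ is any positive integer. If $\mathbf H$ is $F$-stable we write $H=\mathbf H^F$. Characters and sheaves have coefficients in $\Qlb$ unless otherwise stated.

\subsection{Periodic parabolic subgroups}\label{sec:periodic}

Set $\theta:=2\pi/e$ if $e\geq2$ and $\theta:=0$ if $e=1$, and let $\zeta:=\exp(i\theta)$. On the cocharacter group $X_*(\bS)$ of an $F$-stable torus $\bS$, the map $F$ acts as $q\phi$ with $\phi$ of finite order. For an $e$-split Levi subgroup $\bL$, let $\fz$ be the $\zeta$-eigenspace of $\phi$ on $X_*(\zen^\circ(\bL))\otimes\CC$. Since roots are rational, those that vanish on $\fz$ are exactly the roots of $\bL$. Let $\fz^{\rm reg}$ be the complement in $\fz$ of the kernels of the other roots.

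For $x\in\fz^{\rm reg}$, let $\bV(x)$ be generated by the root subgroups for those $\alpha$ such that $\re(\exp(-i\epsilon)\alpha(x))>0$ for all small $\epsilon>0$. We call $\bP(x):=\bV(x)\bL$ a \emph{periodic} parabolic subgroup. It satisfies $F(\bP(x))=\bP(\zeta x)$. The variety
\[Y_x:=\{g\bV(x)\mid g^{-1}F(g)\in\bV(x)F(\bV(x))\}\]
has commuting actions of $G$ on the left and $L$ on the right. If $\bP=\bP(x)$ and $M$ is an $L$-module, we set $H_{\bP}(M):=H_c^*(Y_x)\otimes_LM$. This is the direct sum of all the cohomology groups, not their alternating sum.

After a small rotation we may assume that $\re\alpha(x)\neq0$ for every root $\alpha$ outside $\bL$. If $x_1$ defines a periodic parabolic subgroup $\mathbf Q$ of $\bL$, then $x+\epsilon x_1$ defines $\mathbf Q\bV(x)$, and transitivity of Deligne--Lusztig varieties gives $H_{\mathbf Q\bV(x)}=H_\bP\circ H_{\mathbf Q}$. We say that $\chi\in\Irr(G)$ is \emph{cuspidal} if it occurs in no $H_c^*(Y_x)$ with $\bL<\bG$.

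Fix an $F$-stable maximal torus $\bT$ in an $F$-stable Borel subgroup $\bB$, with Weyl group $W$. Put $\ft:=X_*(\bT)\otimes\mathbb R$, choose a $W\langle\phi\rangle$-invariant scalar product, and extend it bilinearly to $\ft_\CC$. A \emph{datum} is a triple $(I,w,x)$, where $I$ is a set of simple roots, $w\in W$ satisfies $w\phi(I)=I$, and $x\in\ft_\CC$ satisfies $w\phi x=\zeta x$. We also require that $\re x$ is dominant, and that both $x$ and $\re x$ have stabiliser $W_I$. By the Lang--Steinberg theorem, periodic parabolic subgroups correspond to data. Under this correspondence $(\bL,F)$ becomes $(\bL_I,\dot wF)$ and $Y_x$ becomes $\{g\bV_I\mid g^{-1}F(g)\in\bV_I\dot wF(\bV_I)\}$.

For $z\in W$, let $H_G(z)$ be the total compactly supported cohomology of the usual Deligne--Lusztig variety $Y(z)$, on which $G$ and $\bT^{zF}$ act. Given a datum and $u\in W_I$ we have $H_G(uw)=H_\bP(H_L(u))$. Every irreducible character of $L$ occurs in some $H_L(u)$ by \cite[Corollary 7.7]{DL76}.

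\subsection{Automorphisms and centralisers}\label{sec:centralisers}

Here we use the notation of the introduction, and write $q=p^f$ and $(q^e-1)_\ell=\ell^a$. Observe that $f_\ell$ divides $\ell^{a-1}$. Let $\widehat A$ be the group generated by the bijective endomorphisms of $\bG$ that commute with $F$. Then $\widehat A/\langle F\rangle=\Aut(G)$ by \cite[Section 2.5]{GLS98}. Thus $\widehat X:=G\rtimes\widehat A$ acts on $\bG$, and $X=\widehat X/\langle F\rangle$. An element $\xi\in\widehat X$ multiplies the invariant quadratic form on cocharacters by a power $p^{\deg\xi}$. This defines a homomorphism $\deg:\widehat X\to\mathbb Z$ that vanishes on $G$ and has $\deg F=2f$. Each element of $\cen_X(G)$ lifts to an element of $\widehat X$ acting trivially on $\bG$.

Let $\bL$ be $e$-split, put $\bS:=\zen^\circ(\bL)_{\Phi_e}$, and let $Z$ be the Sylow $\ell$-subgroup of $\bS^F$. If $\Lambda$ is the eigenlattice of $\phi$ in $X_*(\bS)\otimes\Zl$ for the root of unity congruent to $q^{-1}$, then $Z\simeq\Lambda/\ell^a\Lambda$. Let $Z_0\simeq\Lambda/\ell\Lambda$ be the subgroup of $\ell^{a-1}$-th powers in $Z$.

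\begin{lem}\label{lem:centraliser}
Under the hypotheses of Theorem \ref{thm:C} we have $\cen^\circ_\bG(Z_0)=\bL$ and $\cen_G(Z_0)=L$.
\end{lem}

\begin{proof}
An element of $\nor_G(\bS)$ that centralises $Z_0$ acts on $\Lambda$ by a matrix of finite order congruent to $1$ modulo the odd prime $\ell$, hence trivially. The eigenspaces of $\phi$ on $X_*(\bS)$ are Galois conjugate, so the element centralises $\bS$. Thus the second equality follows from the first.

Suppose that $\bL$ is minimal. Then $\bS$ is a Sylow $\Phi_e$-torus of $\bM:=\cen_\bG^\circ(Z_0)$, and we have just seen that its relative Weyl group in $\bM$ is trivial. The order of that group is the product of those degrees of $\bM$ that contribute a factor $\Phi_e$ to the order polynomial \cite{LS99}. These degrees therefore equal $1$, so $\bS$ is central in $\bM$ and $\bM=\bL$.

Now let $\ell$ be as in Theorem \ref{thm:A}, and let $k$ be the order of the graph automorphism induced by $F$. For an $F$-stable maximal torus of $\bL$, the map $\phi^{ek}$ is an element of the Weyl group fixing $\fz$ pointwise, so it lies in the Weyl group of $\bL$. Hence $\phi$ has order prime to $\ell$ on $X_*(\zen^\circ(\bL))$, and $Z=\zen^\circ(\bL)^F_\ell=\zen(\bL)^F_\ell$. If $a=1$, the claim is \cite[Proposition 13.19]{CE04}. In general it says that no root outside $\bL$ vanishes on $\Lambda/\ell\Lambda$. This statement and our hypotheses depend on $q$ only through its residue modulo $\ell$, so we may replace $q$ by a prime for which $a=1$.
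\end{proof}

\subsection{The Hecke category and mutations}

Let $r$ be the least common multiple of the orders $|\bT^{zF}|$. Let $\widetilde\bB\to\bB$ be the pull-back of the isogeny $t\mapsto t^r$ of $\bT$, and let $\cB$ be the smooth proper stack $\bG/\widetilde\bB$. The category $\cH:=D^b_c(\bG\backslash(\cB\times\cB))$ is monoidal under convolution, which we write as juxtaposition. It is the direct sum of the monodromic Hecke categories of \cite{LY20} over all pairs of rank one character sheaves on $\bT$ of order dividing $r$.

For $v\in W$, let $\Delta_v$ and $\nabla_v$ be the sums, over all these monodromies, of the perverse standard and costandard objects on the cell of $v$. Angle brackets denote generation as a thick subcategory, and we identify isomorphic objects. We use the following standard facts (see \cite[Sections 2 and 3]{LY20}).
\begin{enumerate}[label=(H\arabic*)]
\item $\Delta_1$ is the unit, $\Delta_v\Delta_{v'}=\Delta_{vv'}$ when the lengths add, and $\Delta_v^{-1}=\nabla_{v^{-1}}$. Thus $\Delta_{\mathbf b}$ is defined for every $\mathbf b$ in the braid group of $W$. The map $F$ induces a monoidal self-equivalence with $F(\Delta_v)=\Delta_{\phi(v)}$.
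\item The $\Delta_v$ generate $\cH$, and $\Hom^*(\Delta_v,\Delta_{v'})=0$ unless $v\leq v'$. For a simple reflection $s$, the cone of $\Delta_s\to\nabla_s$ lies in $\langle\Delta_1\rangle$.
\item $\cH$ is rigid. The subcategory $\cH_I:=\langle\Delta_v\mid v\in W_I\rangle$ is the Hecke category of $\bL_I$. It is admissible, that is, its inclusion has both adjoints.
\end{enumerate}

If $\cA$ is admissible, the projections onto its two orthogonals restrict to inverse equivalences between ${}^\perp\cA$ and $\cA^\perp$, called \emph{mutations} through $\cA$. We include no shift, so an object and its mutation agree in $\cH/\cA$. If $\cA$ is stable under left or right multiplication by $\cH_I$, then so are its orthogonals by rigidity, and the mutations commute with this multiplication.

\begin{defin}
A sequence $(E_1,\dots,E_k)$ in $\cH$ is an \emph{$I$-basis} if each functor $A\mapsto AE_j$ is fully faithful on $\cH_I$, the subcategories $\cH_IE_j$ generate $\cH$, and $\Hom^*(\cH_IE_j,\cH_IE_i)=0$ for $j>i$. A \emph{basis} is an $\emptyset$-basis.
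\end{defin}

The subcategories $\cH_IE_j$ are admissible by (H3). Every object therefore has a canonical filtration with factors $A_jE_j$, where $A_j\in\cH_I$. We call the $A_j$ its \emph{coordinates}. They are exact functors commuting with left multiplication by $\cH_I$. For a basis we have $\cH_\emptyset E_j=\langle E_j\rangle$. Bases are preserved by $F$ and by multiplication with any $\Delta_{\mathbf b}$ on either side.

Attach the terms of a basis to points of $\CC$ with decreasing real parts, and let the points move without colliding. We use the following rule: \emph{when two points exchange their horizontal order, the one passing below keeps its object $E$, and the object of the other is mutated through $\langle E\rangle$.} The result is a basis. By the braid relations for mutations \cite{BK89}, it depends only on the homotopy class of the motion. The same rule applies to semiorthogonal sequences of admissible subcategories. If a cluster of points passes above another cluster, its objects are mutated through the subcategory generated by the objects of the latter.

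\begin{lem}\label{lem:twist}
If a semiorthogonal sequence $(\cA_1,\dots,\cA_k)$, formed by consecutive segments of a basis, is fixed by the full twist, then its terms are mutually orthogonal.
\end{lem}

\begin{proof}
We work inside $\langle\cA_1,\dots,\cA_k\rangle$. The half twist and its inverse replace $\cA_1$ by the two orthogonals of $\langle\cA_2,\dots,\cA_k\rangle$, one of which is $\cA_1$ itself. By hypothesis these coincide, so $\cA_1$ is orthogonal to the other terms on both sides. Then $(\cA_2,\dots,\cA_k)$ is also fixed by the full twist, and we conclude by induction.
\end{proof}

\section{Bases of the Hecke category}\label{sec:bases}

\subsection{A flat family of bases}

For $m=(x,y)\in\ft_\CC^2$ and $v\in W$ put
\[f_v(m):=\langle x,v\bar y\rangle .\]
Let $\cM$ be the set of those $m$ for which these values are pairwise distinct. It is Zariski open in the coordinates $(x,\bar y)$, and both $x$ and $y$ are regular on it. Call $m$ \emph{generic} if $\re x$ and $\re y$ are regular and the numbers $\re f_v(m)$ are pairwise distinct. Write $\ch(x)\in W$ for the element sending the dominant chamber to that of $\re x$.

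A path in $\cM$ between generic points has two components. They define elements $\mathbf b_1$ and $\mathbf b_2$ of the braid group of $W$, where crossing the wall of $\alpha$ with $\alpha(x)$ turning anticlockwise gives a positive generator. We \emph{transport} a basis attached to the points $f_v$ along the path by applying $E\mapsto\Delta_{\mathbf b_1}^{-1}E\Delta_{\mathbf b_2}$ and mutating according to the motion of the $f_v$. Self-equivalences commute with mutations, so transport is compatible with composition of paths.

\begin{theo}\label{thm:flat}
There is a unique family of bases $(E_v(m))_{v\in W}$, indexed by the generic points $m$, that is compatible with transport and satisfies $E_v(x,y)=\Delta_{\ch(x)^{-1}v\ch(y)}$ for real $x$ and $y$.
\end{theo}

\begin{proof}
Let $x$ and $y$ be real and dominant, with stabilisers $W_x$ and $W_y$. If $\alpha>0$ and $v<s_\alpha v$, then $f_v-f_{s_\alpha v}$ is a positive multiple of $\alpha(x)\alpha(vy)\geq0$. Hence
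\begin{equation}\label{eq:monotone}
v\leq v'\ \text{ implies }\ f_v\geq f_{v'},\ \text{ with equality only if }v'\in W_xvW_y.
\end{equation}
By (H2), the prescribed objects form a basis at each real generic point.

We first check that these bases are compatible with paths on which $y$ is constant and real. The possible $x$ form the complement of a complexified real hyperplane arrangement. It is therefore enough to consider a small anticlockwise half-turn around a general real point of one hyperplane (see \cite{Sal87}). Three points of $Wy$ are never collinear. So the values that meet on the hyperplane do so in disjoint pairs, and each pair makes an anticlockwise half-turn.

If the hyperplane is not a reflecting hyperplane, then $\mathbf b_1=1$, and the two objects in each pair are orthogonal by \eqref{eq:monotone}. Thus no object changes. Otherwise we may assume that $x$ and $y$ are dominant and that $x$ crosses the wall of a simple reflection $s$. The pairs are $\{sv,v\}$ with $sv<v$, and $f_v$ lies on the left and passes below. So $E_v$ becomes $\Delta_s^{-1}\Delta_v=\Delta_{sv}$, while $E_{sv}$ becomes the mutation of $\nabla_s\Delta_{sv}$ through $\langle\Delta_{sv}\rangle$. The cone of $\Delta_v=\Delta_s\Delta_{sv}\to\nabla_s\Delta_{sv}$ lies in $\langle\Delta_{sv}\rangle$, and $\Delta_v\in{}^\perp\langle\Delta_{sv}\rangle$. Hence this mutation is $\Delta_v$, as required.

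If instead $x$ is constant and real, the same argument applies with the pairs turning clockwise. For $vs<v$ the value $f_{vs}$ passes below, and $E_{vs}$ becomes $\Delta_{vs}\Delta_s=\Delta_v$. The object $E_v$ becomes the mutation of $\Delta_v\Delta_s$ through $\langle\Delta_v\rangle$, which is $\Delta_v\nabla_s=\Delta_{vs}$.

Any two real generic points are joined by a sequence of paths of these two kinds. It remains to show that such paths generate $\pi_1(\cM)$. There is a dense Zariski open set $U\subseteq\ft_\CC$ over which the second projection restricts to a locally trivial fibration $\cM_U\to U$ with connected fibres \cite[Corollaire 5.1]{Ver76}. Real points are Zariski dense, so we can choose a real point $(x_0,y_0)\in\cM_U$. The set $U'$ of those $y\in U$ with $(x_0,y)\in\cM$ is Zariski open and dense, and hence $\pi_1(U')\to\pi_1(U)$ is onto. Therefore $\pi_1(\cM_U)$ is generated by loops with $y=y_0$ and loops with $x=x_0$. Finally, $\pi_1(\cM_U)\to\pi_1(\cM)$ is onto.
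\end{proof}

By uniqueness, for $g,g'\in W$ we have
\begin{equation}\label{eq:equivariance}
E_{gvg'^{-1}}(gx,g'y)=E_v(x,y),\qquad E_{\phi(v)}(\phi x,\phi y)=F(E_v(x,y)).
\end{equation}
Now rotate $x$ and $y$ simultaneously through the angle $\theta\leq\pi$. The values $f_v$ do not move, and each wall is crossed at most once, anticlockwise. Setting $\rot(x):=\ch(x)^{-1}\ch(\zeta x)$, we get
\begin{equation}\label{eq:rotation}
E_v(\zeta x,\zeta y)=\Delta_{\rot(x)}^{-1}\,E_v(x,y)\,\Delta_{\rot(y)}
\end{equation}
whenever both points are generic.

\subsection{Bases adapted to parabolic subgroups}

Fix two sets $I$ and $I'$ of simple roots. By a \emph{bimodule} we mean a thick subcategory of $\cH$ stable under $\cH_I$ on the left and $\cH_{I'}$ on the right. For $\delta\in W_I\backslash W/W_{I'}$, let $v_\delta$ be its shortest element and let $\cH_\delta$ be the bimodule $\langle\Delta_v\mid v\in\delta\rangle$.

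Let $\fT$ be the convex set of those $(x,y)$ fixed by $W_I\times W_{I'}$ whose real parts are dominant with stabilisers exactly $W_I$ and $W_{I'}$. On $\fT$ the function $f_v=:f_\delta$ depends only on the double coset $\delta$ of $v$. Call $m\in\fT$ \emph{separated} if distinct values $f_\delta(m)$ have distinct real parts. Near such a point the values $f_v$ form clusters lying in disjoint vertical strips.

Let $m=(x,y)\in\fT$ and $v\in\delta$, and set $W_v:=W_I\cap vW_{I'}v^{-1}$. Take $\eta\in\ft_\CC$ whose real part lies on no reflecting hyperplane of $W_v$. For $0<\epsilon'\ll\epsilon\ll1$ put
\begin{equation}\label{eq:leading}
m(v,\eta):=\bigl(x+\epsilon vy+\epsilon'\eta,\ y+v^{-1}(\epsilon x+\epsilon'\eta)\bigr).
\end{equation}
A generic point sufficiently close to some $m(v,\eta)$ is called \emph{leading for $v$}. At such a point, $f_v$ lies strictly to the right of all other $f_{v'}$ with $v'\in\delta$. Indeed, let $u\in W_I$ and $u'\in W_{I'}$. The coefficient of $\epsilon$ in $f_{uvu'}$ is
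\[\langle vy,uv\bar y\rangle+\langle x,vu'v^{-1}\bar x\rangle .\]
Its real part is maximal exactly when $u$ and $vu'v^{-1}$ lie in $W_v$. For $1\neq u\in W_v$, the difference $f_{uv}-f_v=\epsilon'^2\langle\eta,u\bar\eta-\bar\eta\rangle$ has negative real part.

The construction \eqref{eq:leading} is $W_I\times W_{I'}$-equivariant. Up to this action we may assume that $v=v_\delta$ and that $\re\eta$ is dominant for $W_v$. Both real parts in \eqref{eq:leading} are then regular and dominant, and we say that the leading point is \emph{normalised}.

\begin{prop}\label{prop:parabolic}
Let $m\in\fT$ be separated.
\begin{enumerate}
\item For generic $m'$ near $m$, the category $\cA_\delta:=\langle E_v(m')\mid v\in\delta\rangle$ is a bimodule independent of $m'$. If $\delta\neq\delta'$ and $f_\delta(m)=f_{\delta'}(m)$, then $\cA_\delta$ and $\cA_{\delta'}$ are mutually orthogonal.
\item The object $E_\delta:=E_v(m')$, where $v\in\delta$ and $m'$ is leading for $v$, depends only on $\delta$. There is an equivalence of bimodules $\cH_\delta\to\cA_\delta$ sending $\Delta_{v_\delta}$ to $E_\delta$.
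\end{enumerate}
\end{prop}

\begin{proof}
We start with a reduction. Suppose that at one generic $m'$ near $m$ the categories in (i) are bimodules with the stated orthogonality. Along a path near $m$, the braids $\mathbf b_1$ and $\mathbf b_2$ lie in the braid groups of $W_I$ and $W_{I'}$. Each mutation either involves a single double coset or is trivial by orthogonality. So (i) holds. Moreover, $E_v$ does not change along a path with regular dominant real parts on which $f_v$ stays to the right of the other values indexed by $\delta$. Normalised leading points are joined by such paths, since the normalised $\eta$ form a convex set. Together with \eqref{eq:equivariance}, this shows that $E_\delta$ is well defined.

If $m$ is real, take $m'$ real and dominant. Then $\cA_\delta=\cH_\delta$ and $E_\delta=\Delta_{v_\delta}$, and orthogonality follows from \eqref{eq:monotone}.

Next, let $\fT^\circ\subseteq\fT$ be the set where $f_\delta\neq f_{\delta'}$ unless these functions agree on all of $\fT$. It is the complement of a complex hypersurface in $\fT$, so it is connected and contains real points. Join a real point of $\fT^\circ$ to a separated $m\in\fT^\circ$ by a path in $\fT^\circ$, and follow this path with a normalised leading point. Then $\mathbf b_1=\mathbf b_2=1$, and the clusters never merge. The motion of the values is thus homotopic to a motion inside each cluster followed by a motion of whole clusters. The first motion changes neither the $\cA_\delta$ nor the leading object, as in the reduction above. The second applies to each cluster a sequence of mutations through bimodules, and these are equivalences of bimodules. So the proposition holds at $m$.

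Finally, let $m=(x,y)$ be any separated point. Suppose that the proposition holds at $m_s=(x+s\xi,y)$ for some $W_I$-fixed $\xi$ and all small $s\in\CC$ in general position. Each $f_\delta(m_s)$ is an affine function of $s$. As $s$ runs around a small circle, the clusters of $m_s$ that merge at $m$ therefore perform a full twist, while $\mathbf b_1=\mathbf b_2=1$. By Theorem \ref{thm:flat} and Lemma \ref{lem:twist}, the corresponding categories are mutually orthogonal. The reduction above now gives (i) at $m$, and shows that $\cA_\delta$ and $E_\delta$ are the same at $m$ and at $m_s$. The same argument applies to a perturbation of $y$. A general perturbation of $x$ followed by one of $y$ leads into $\fT^\circ$, which completes the proof.
\end{proof}

\section{A Mackey inequality}\label{sec:mackey}

\subsection{Traces of Frobenius}

For $E\in\cH$ define the complex of $G$-modules $\Tr_\bG(E):=R\Gamma_c(\cB,(F,{\rm id})^*E)$. The map $(F,{\rm id}):\cB\to\bG\backslash(\cB\times\cB)$ is smooth by Lang's theorem. So, up to a shift, $\Tr_\bG(\nabla_{z^{-1}})$ is the ordinary cohomology of the quotient stack of $Y(z)$ by $\bT^{zF}$ acting through $r$-th powers. This action is trivial by the choice of $r$. Poincar\'e duality gives, after forgetting the grading,
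\begin{equation}\label{eq:trace}
H^*\bigl(\Tr_\bG(\Delta_z^{-1})\bigr)\simeq H_G(z)^*.
\end{equation}
Fix a datum $(I,w,x)$ with variety $Y$, and write $\bL=\bL_I$. We define $\Tr_\bL$ on $\cH_I$ in the same way, using $\dot wF$. The next lemma says that a trace is the sum of the diagonal entries.

\begin{lem}\label{lem:trace}
Let $E\in\cH$, let $(E_1,\dots,E_k)$ be an $I$-basis, and let $A_j$ be the $j$-th coordinate of $\Delta_wF(E_j)E$. Up to a shift, the complex of $L$-modules $(R\Gamma_c(Y)\otimes\Tr_\bG(E))^G$ is an iterated extension of the complexes $\Tr_\bL(A_j)$, each occurring once.
\end{lem}

\begin{proof}
We ignore the shifts caused by unipotent groups. Put $\bV:=\bV_I$ and $\bV':={}^{\dot w}F(\bV)$. The group $\bL$ acts on the stacks $\cZ:=\bV\backslash\cB$ and $\cZ':=\bV'\backslash\cB$, and on the analogue $\cB_I$ of $\cB$ for $\bL$. For two of these stacks set $\cK(S,S'):=D^b_c(\bL\backslash(S\times S'))$, with the composition $M\circ M':=p_{13!}(p_{12}^*M\otimes p_{23}^*M')$. Then $\cK(\cB_I,\cB_I)=\cH_I$ and $\cK(\cB_I,\cZ)=\cH$, with composition given by convolution. Translation by $\dot w$ identifies $\cK(\cB_I,\cZ')$ with $\cH$ as well.

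For $C\in\cK(\cB_I,\cZ)$, let $C^\dagger$ be the transpose of its Verdier dual, suitably shifted. Since $\cB_I$ is homogeneous, smooth and proper, the K\"unneth formula shows that $-\circ C^\dagger$ is left adjoint to
\[-\circ C:\cK(S,\cB_I)\to\cK(S,\cZ)\]
for every $S$. Taking $S=\cB_I$ gives $E_j\circ E_j^\dagger\simeq\Delta_1$, and $E_j\circ E_i^\dagger=0$ for $j>i$. Taking $S=\cZ'$, we deduce that the functors $-\circ E_j$ are fully faithful, with left admissible semiorthogonal images.

These images generate $\cK(\cZ',\cZ)$. Indeed, if $M\circ E_j^\dagger=0$ for all $j$, then $M\circ C^\dagger=0$ for all $C\in\cH$. If $v$ is shortest in $W_Iv$, then the cell of $v$ is a single $\bV$-orbit, and the $\bL$-translates of these orbits cover $\cB$. So the objects $M\circ\nabla_v^\dagger$ compute all the stalks of $M$, and $M=0$.

Let $\Phi\in\cK(\cZ',\cZ)$ be the direct image with compact supports of $E$ under
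\[(\bV\cap\bV')\backslash(\cB\times\cB)\to\cZ'\times\cZ .\]
Since $\bV/(\bV\cap\bV')=\bB/(\bB\cap{}^w\bB)$, base change gives $C\circ\Phi=\Delta_wCE$ for $C\in\cH$. By the previous paragraph, $\Phi$ has a filtration with factors $M_j\circ E_j$, where $M_j\in\cK(\cZ',\cB_I)$. Composing on the left with $F(E_j)$ shows that $F(E_j)\circ M_j=A_j$.

The map $\dot wF:\cZ\to\cZ'$ induces an equivalence on \'etale sheaves. Define an exact functor from $\cK(\cZ',\cZ)$ to complexes of $L$-modules by $\Tr(M):=R\Gamma_c(\cZ,(\dot wF,{\rm id})^*M)$. Both $\Tr(M_j\circ E_j)$ and $\Tr_\bL(F(E_j)\circ M_j)$ are the compactly supported cohomology of $\cZ\times\cB_I$ with coefficients $M_j(\dot wF(z),b)\otimes E_j(b,z)$. Hence $\Tr(\Phi)$ is an iterated extension of the $\Tr_\bL(A_j)$.

On the other hand, $\Tr(\Phi)$ is the compactly supported cohomology of $\bV\bV'\times\cB$ with coefficients $E(h\dot wF(b),b)$. Pull this back along the Galois covering $g^{-1}F(g)=h\dot w$, which has group $G$. The total space of this covering is a $\bV$-bundle over $Y$. Since $E$ is $\bG$-equivariant, the coefficients become $E(F(gb),gb)$. The change of variable $b\mapsto gb$ now gives $\Tr(\Phi)\simeq(R\Gamma_c(Y)\otimes\Tr_\bG(E))^G$, where $l\in L$ acts by $g\mapsto gl^{-1}$.
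\end{proof}

\subsection{Cuspidal series}

\begin{theo}\label{thm:mackey}
Let $\bP$ and $\bP'$ be periodic parabolic subgroups with Levi complements $\bL$ and $\bL'$, and suppose that the semisimple rank of $\bL$ is at least that of $\bL'$. Let $\lambda\in\Irr(L)$ be cuspidal, and let $M=H_{L'}(u)$ for some $u$. Then
\[\dim\Hom_G\bigl(H_{\bP'}(M),H_\bP(\lambda)\bigr)\leq\sum_g\dim\Hom_L({}^gM,\lambda),\]
where $g$ runs over $L\backslash\{g\in G\mid{}^g\bL'=\bL\}$.
\end{theo}

\begin{proof}
Choose corresponding data $(I,w,x)$ and $(I',w',y)$. After multiplying $y$ by a complex number close to $1$, we may assume that $m=(x,y)$ is separated. Put
\[\phi_1:=w\phi,\qquad\phi_2:=w'\phi,\qquad v^*:=\phi_1v\phi_2^{-1},\qquad\Psi(E):=\Delta_wF(E)\Delta_{w'}^{-1}.\]
If $m'=(x',y')$ is near $m$, then so is $m''=(x'',y''):=(\zeta^{-1}\phi_1x',\zeta^{-1}\phi_2y')$. Assume that both are generic. We have $\rot(x'')=cw$ and $\rot(y'')=c'w'$ with $c\in W_I$ and $c'\in W_{I'}$, and the lengths add. By \eqref{eq:equivariance} and \eqref{eq:rotation},
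\begin{equation}\label{eq:psi}
\Psi(E_v(m'))=\Delta_c^{-1}\,E_{v^*}(m'')\,\Delta_{c'}.
\end{equation}
In the notation of Proposition \ref{prop:parabolic}, it follows that $\Psi(\cA_\delta)=\cA_{\delta^*}$.

For $v=v_\delta$, the group $W_v$ is the standard parabolic subgroup attached to $I_\delta:=I\cap v(I')$. The shortest representatives of $W_I\backslash\delta$ are the elements $vz$, where $z$ runs over the shortest representatives of $v^{-1}W_vv\backslash W_{I'}$, and $\Delta_{vz}=\Delta_v\Delta_z$. By Proposition \ref{prop:parabolic}, the objects $E_\delta\Delta_z$, for all $\delta$ and $z$ in a suitable order, form an $I$-basis. We also have
\begin{equation}\label{eq:commute}
E_\delta\Delta_{v^{-1}tv}=\Delta_tE_\delta\qquad(t\in W_v),
\end{equation}
because this holds for $\Delta_v$. Hence all coordinates of the objects of $E_\delta\cH_{I'}$ lie in $\cH_{I_\delta}$.

Apply Lemma \ref{lem:trace} to this $I$-basis and to $E=\Delta_{uw'}^{-1}$, tensor with $\lambda$, and take $L$-invariants. By \eqref{eq:trace}, the total cohomology of the resulting complex is the space on the left-hand side of the inequality. We must therefore estimate the contributions of the diagonal coordinates of the functor $\Psi(-)\Delta_u^{-1}$. Those belonging to $\delta$ vanish if $\delta^*\neq\delta$.

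Suppose that $\delta^*=\delta$ and let $v=v_\delta$. The map $m'\mapsto m''$ sends $m(v_1,\eta)$ to $m(v_1^*,\zeta^{-1}\phi_1\eta)$. Choosing $\eta$ in general position, we can thus arrange that $m''$ is a normalised leading point near $m(v,\eta)$ and that $m'$ is also leading. Then \eqref{eq:psi} reads
\[\Psi(E_\delta)=\Delta_c^{-1}E_\delta\Delta_{c'},\]
where $c\in W_I$ is determined by the condition that $c^{-1}\re(\zeta(\epsilon vy+\epsilon'\eta))$ is dominant for $W_I$. It follows that $\Psi(E_\delta\Delta_z)\Delta_u^{-1}\in\Delta_c^{-1}E_\delta\cH_{I'}$. So the diagonal coordinates belonging to $\delta$ lie in $\Delta_c^{-1}\cH_{I_\delta}$.

Assume first that $I_\delta\neq I$. Let $\nu$ be the orthogonal projection of $vy$ onto the span of the coroots of $I$. Its real part is dominant for $W_I$, and both $\nu$ and $\re\nu$ have stabiliser $W_v$ in $W_I$. Since $\phi_1vy=\zeta v^*y$ and $v^*\in\delta$, the vectors $\phi_1\nu$ and $c^{-1}\zeta\nu$ are $W_I$-conjugate. Both have real parts dominant for $W_I$, so they are equal. Write $c=c_1c_0$ with $c_1\in W_v$ and $c_0\phi_1(I_\delta)=I_\delta$. Then $(I_\delta,c_0,\nu)$ is a datum for $(\bL_I,\dot wF)$, and it defines a proper periodic parabolic subgroup $\mathbf Q$ of $\bL$. The category $\Delta_c^{-1}\cH_{I_\delta}$ is generated by the objects $\Delta_{tc_0}^{-1}$ with $t\in W_v$. Their traces are dual to the modules $H_L(tc_0)$, which lie in the image of $H_{\mathbf Q}$ and hence do not involve $\lambda$. So $\delta$ contributes nothing.

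Assume now that $I_\delta=I$. Since $|I|\geq|I'|$, we have $v(I')=I$, $\delta=W_Iv$ and $v^*=v$. The roots of $I$ vanish on $x$ and on $vy$, so $c$ and $c'$ are determined by $\zeta\eta$ and $v^{-1}\zeta\eta$ respectively. Thus $c'=v^{-1}cv$, and \eqref{eq:commute} gives
\[\Psi(E_\delta)\Delta_u^{-1}=\Delta_{vuv^{-1}}^{-1}E_\delta .\]
So $\delta$ contributes $\Hom_L(H_L(vuv^{-1}),\lambda)$. By Lang's theorem these elements $v$ correspond bijectively to the cosets $Lg$ in the statement, and $H_L(vuv^{-1})\simeq{}^gM$.
\end{proof}

\begin{cor}\label{cor:series}
Every $\chi\in\Irr(G)$ occurs in $H_\bP(\lambda)$ for some periodic parabolic subgroup $\bP$, with Levi complement $\bL$, and some cuspidal $\lambda\in\Irr(L)$. The subgroup $\bL$ is unique up to $G$-conjugacy.
\end{cor}

\begin{proof}
For existence, take $\bL$ minimal such that $\chi$ occurs in some $H_\bP(\lambda)$, and use transitivity. Suppose that $(\bP',\bL',\lambda')$ is a second choice. By symmetry we may assume that Theorem \ref{thm:mackey} applies. If $\lambda'$ occurs in $H_{L'}(u)$, the left-hand side is non-zero, so the sum on the right is not empty.
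\end{proof}

\section{The action of the normaliser}\label{sec:normaliser}

We now assume the hypotheses of Theorem \ref{thm:C}, and apply the previous sections to the group $\bK$. Put $X_\bK:=\nor_X(\bK)$ and $N:=\nor_{X_\bK}(\bL)$, and let $\widehat N$ be the preimage of $N$ in $\widehat X$. For $K\leq J\leq X_\bK$ write $N_J:=N\cap J$. The groups $Z_0\leq Z$ of Section \ref{sec:centralisers} are normal in $N$. We replace varieties by their perfections. This does not affect cohomology, and it makes $\widehat X$ act on $\bG$ by automorphisms.

\subsection{Braid operators}

We describe the operators of \cite{BM97} and \cite{DM14} as the monodromy of a local system on $\fz^{\rm reg}$. Given three parabolic subgroups with Levi complement $\bL$, say that $\bP'$ lies \emph{between} $\bP$ and $\bP''$ if their unipotent radicals satisfy $\bV\cap\bV''\leq\bV'$. In this case $g^{-1}g''\in\bV\bV''$ if and only if there is a coset $g'\bV'$ with $g^{-1}g'\in\bV\bV'$ and $g'^{-1}g''\in\bV'\bV''$, and this coset is unique (see \cite[Section 6]{BDR17}).

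Suppose that $e\geq2$, and let $x'$ be close to $x\in\fz^{\rm reg}$. Comparing the arguments of the numbers $\alpha(x)$ and $\alpha(x')$, we see that $\bP(x')$ lies between $\bP(x)$ and $\bP(\zeta x)$, and that $\bP(\zeta x)$ lies between $\bP(x')$ and $\bP(\zeta x')$. Taking $g''=F(g)$ above, we obtain a $K\times L$-equivariant map
\[Y_x\to Y_{x'},\qquad g\bV(x)\mapsto g'\bV(x').\]
It sends $\bV(x)$ to $\bV(x')$. Repeating the construction gives maps $Y_{x'}\to Y_{\zeta x}\to Y_{\zeta x'}$, and the composite of any two consecutive maps is $F$. So they are all isomorphisms. By uniqueness of $g'\bV'$, they are transitive for $x$, $x'$ and any $x''$ close to $x'$. The $Y_x$ therefore form a local system on the connected space $\fz^{\rm reg}$. Transport along the rotation from $x$ to $\zeta x$ is the map $F$.

If $e=1$, then $\Zl[Y_x]=\Zl Ke_{V(x)}$, where $e_V$ is the averaging idempotent of $V$. In this case we use right multiplication by $e_{V(x')}$. This is an isomorphism by \cite{HL94}, and transitivity holds because $e_Ve_{V'}e_{V''}=e_Ve_{V''}$ when $\bP'$ lies between $\bP$ and $\bP''$. In both cases it follows that $H_\bP$ does not depend on the periodic parabolic subgroup $\bP$.

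The group $\widehat N$ acts linearly on $\fz$, and the local system is $\widehat N$-equivariant. The space $\fz$, its hyperplanes and this action are defined over $\mathbb Q(\zeta)$. Choose a $\mathbb Q(\zeta)$-rational point $x_0\in\fz^{\rm reg}$ and take $Y=Y_{x_0}$. Let $\Gamma$ be the group of pairs $(\xi,\beta)$, where $\xi\in\widehat N$ and $\beta$ is a homotopy class of paths from $x_0$ to $\xi x_0$. With $\Pi:=\pi_1(\fz^{\rm reg},x_0)$, we have an exact sequence
\[1\to\Pi\to\Gamma\to\widehat N\to1.\]
Elements of $\widehat N$ that act trivially on $\fz$, such as those of $L$, are lifted to $\Gamma$ using the constant path. The formula
\[[j,y]\cdot(\xi,\beta):=[j\xi,\xi^{-1}(\beta_*y)]\]
defines a right action of $\Gamma$ on $X_\bK\times_KY$, or on its permutation module when $e=1$. It commutes with $X_\bK$ and extends the action of $L$. Elements lying above $N_J$ preserve $Y_J:=J\times_KY$. The element $F\in\widehat N$ acts on $\fz$ as $q\zeta$. Its lift $\widetilde F\in\Gamma$, given by rotating through $\theta$ and then rescaling, acts trivially. Since $\varepsilon$ is $N$-invariant, $\Gamma$ acts on $\cV_{X_\bK}$.

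\subsection{A congruence for traces}

Let $\KK$ be a sufficiently large finite extension of $\Ql$, with ring of integers $\cO$. For an endomorphism $b$ of $H_c^*(Y_J,\KK)$, let $\tau(b)$ be its Lefschetz number divided by $|J|$. Let $\tau_0$ be the linear form on a group algebra giving the coefficient of $1$. Below, $z\in\zen(\cO J)$ acts on the left and $\gamma\in\Gamma$ is an element with image $n\in N_J$.

\begin{lem}\label{lem:smith}
We have $\tau(z\gamma)\in\cO$. If $n$ centralises $Z$, then $\tau(z\gamma)\equiv\tau_0(zn)\pmod{\ell^a}$.
\end{lem}

\begin{proof}
Observe that a subgroup of $Z$ not containing $Z_0$ has index divisible by $\ell^a$.

Let $e\geq2$. If a finite group $H$ acts on a variety, its compactly supported cohomology is represented, functorially up to homotopy, by a bounded complex whose terms are summands of sums of modules $\cO[H/S]$, with $S$ a point stabiliser \cite{Ric94}, \cite{Rou02}. The trace of an $H$-endomorphism of $\cO[H/S]$ is divisible by $|H:S|$. The point stabilisers of $J$ on $Y_J$ are $p$-groups, and this gives the first claim.

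Suppose that $n$ centralises $Z$, so that $z\gamma$ commutes with $H=J\times Z$. Let $Y'$ be the $J$-orbit of $[1,\bV(x_0)]$. This orbit is free, because no root belongs to all the groups $\bV(\zeta^ix_0)$. The element $\gamma$ acts on $Y'\simeq J$ as right multiplication by $n$, so $Y'$ contributes $\tau_0(zn)$. By \cite[Section 3.A]{BDR17}, an $\ell$-subgroup of $H$ fixing a point of $Y_J$ is $J$-conjugate to the diagonal copy of some $Q\leq Z$, in such a way that the point is moved into $Y$. Moreover, the fixed points of this diagonal copy on $Y$ form the Deligne--Lusztig variety of $\cen_\bK(Q)$. If $Z_0\leq Q$, that variety is $L\subseteq Y'$ by Lemma \ref{lem:centraliser}. Hence every point stabiliser on $Y_J\setminus Y'$ has index divisible by $\ell^a|J|_\ell$, and the congruence follows.

Let $e=1$ and $V=V(x_0)$. The module $\cO Je_V$ is projective, which gives the first claim. Suppose first that the path defining $\gamma$ crosses all walls anticlockwise. Then $\tau(z\gamma)=\tau_0(ze_{V_0}\cdots e_{V_k}n)$ for certain unipotent radicals $V_i$, and $|V_i|\equiv1\pmod{\ell^a}$. By Lemma \ref{lem:centraliser}, all $Z$-conjugacy classes in $V_0\times\dots\times V_k$ except that of the identity have size divisible by $\ell^a$. This proves the congruence for such $\gamma$. In general, let $\pi_0\in\Pi$ be the full rotation, which is central in $\Gamma$. A full rotation can be represented by anticlockwise wall crossings starting with any given wall of a chamber. So $\gamma\pi_0^j$ is of the above form for all large $j$. Since $\pi_0$ acts invertibly on $\cO Je_V$, we can choose $j$ such that $\pi_0^j$ acts trivially modulo $\ell^a$, and then $\tau(z\gamma)\equiv\tau(z\gamma\pi_0^j)\pmod{\ell^a}$.
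\end{proof}

Choose an $N$-stable order $\fO\simeq\prod_\lambda{\rm Mat}_{\lambda(1)}(\cO)$ in $\KK L\varepsilon$ containing $\cO L\varepsilon$. It exists because each $\lambda$ has a lattice stable under an associated projective representation of $N_\lambda$. Put
\[\fO_J:=\bigoplus_{n\in N_J/L}\fO n\subseteq\KK N_J\varepsilon,\qquad h:=\sum_{\lambda\text{ cuspidal}}\frac{|L|}{\lambda(1)}e_\lambda,\]
and define $s(b):=\tau_0(hb)$ and $s'(b):=\tau(hb)$. On $\fO$ the form $s$ is the sum of the matrix traces, and it vanishes on the other components of $\fO_J$. So $s$ is a symmetrising form on $\fO_J$. Write $z_Z$ for the truncation of $z$ to $\cen_J(Z)$.

\begin{lem}\label{lem:congruence}
For $b\in\fO$ we have $s'(zb\gamma)\equiv s(z_Zbn)\pmod\ell$. If $J=K$, the congruence holds modulo $\ell^a$.
\end{lem}

\begin{proof}
Let $u:=\sum_{l\in L}\tau(zl^{-1}\gamma)\,l\in\cO L$, so that $s'(zb\gamma)=s(bu)$. If $n$ centralises $Z$, the result follows from Lemma \ref{lem:smith}. Otherwise $s(z_Zbn)=0$. Since $\tau$ is invariant under conjugation by $Z$, the element $u$ is invariant under multiplication by $[Z,n]$. It is therefore a multiple, in $\cO L$, of the sum of the elements of this central subgroup. That sum acts on each $\lambda$ as $0$ or $|[Z,n]|$, and $\ell$ divides $|[Z,n]|$. If $J=K$, then $n\notin L$ does not centralise $Z_0$, so $[Z,n]$ contains an element of order $\ell^a$.
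\end{proof}

Let $\fA$ be the $\cO$-span of the operators $b\gamma$ on $\KK\otimes\cV_K$, where $b\in\fO$ and $\gamma$ lies above $N_K$. It is a subring of $\End_K(\KK\otimes\cV_K)^{\rm op}$, and it acts on each $\KK\otimes\cV_J$. Choose lifts $\gamma_n\in\Gamma$ of a set of representatives $n$ of $N_K/L$. Define a map of $\fO$-bimodules $\iota:\fO_K\to\fA$ by $\iota(bn)=b\gamma_n$.

\begin{prop}\label{prop:order}
The map $\iota$ is bijective, $\fA$ spans $\End_K(\KK\otimes\cV_K)^{\rm op}$, and $\Pi$ acts through $1+\ell^a\fA$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:congruence} we have $s'(\iota(b)\iota(b'))\equiv s(bb')\pmod{\ell^a}$ for $b,b'\in\fO_K$. Hence $\iota$ is injective, and $s'$ defines a unimodular form on its image.

For $\mu,\lambda\in\Irr(L)$ with $\lambda$ cuspidal, let $t(\mu,\lambda)$ be the number of $n\in N_K/L$ with ${}^n\mu=\lambda$. Injectivity of the bimodule map $\iota$ gives
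\[\dim\Hom_K(H_\bP(\mu),H_\bP(\lambda))\geq t(\mu,\lambda).\]
This is trivially true if $\mu$ is not cuspidal. Theorem \ref{thm:mackey} gives the opposite inequality after summing over the constituents $\mu$ of any $H_L(u)$, counted with multiplicities. Since every $\mu$ occurs in some $H_L(u)$, equality always holds. So $\iota(\fO_K)$ is a self-dual lattice in the whole endomorphism algebra.

By Lemma \ref{lem:congruence}, $\fA$ pairs integrally with this lattice, and so it is equal to it. For $\pi\in\Pi$, the same lemma shows that $\pi-1$ pairs with the lattice into $\ell^a\cO$. Hence $\pi-1\in\ell^a\fA$.
\end{proof}

\subsection{From the braid group to the normaliser}

\begin{prop}\label{prop:action}
The right action of $L$ on $\cV_{X_\bK}$ extends to a $\Ql$-linear action of $N$ such that each $n\in N$ acts by an element of $(1+\ell\fA)\gamma$, where $\gamma\in\Gamma$ is any lift of $n$. Each $c\in\cen_X(G)$ acts by $j\otimes v\mapsto jc\otimes v$.
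\end{prop}

\begin{proof}
Let $\Pi_\ell$ be the pro-$\ell$ completion of $\Pi$, and let $\Gamma_\ell$ be the corresponding extension of $\widehat N$ by $\Pi_\ell$. By Proposition \ref{prop:order}, the action of $\Gamma$ induces an action $\rho$ of $\Gamma_\ell$.

The elements of $\Gamma_\ell$ are pairs $(\xi,\beta)$ with $\beta$ a pro-$\ell$ \'etale path between the rational points $x_0$ and $\xi x_0$. So $\Gal(\overline{\mathbb Q}/\mathbb Q(\zeta))$ acts on $\Gamma_\ell$ by automorphisms that are trivial on the quotient $\widehat N$. The abelianisation of $\Pi_\ell$ is a sum of copies of $\Zl(1)$, one for each hyperplane. Since $\ell\nmid e$, the cyclotomic character maps onto $\Zl^\times$. We can therefore choose such an automorphism $\varphi$ acting on this abelianisation as a topological generator $t$ of $\Zl^\times$.

Let $\mathfrak i$ be the augmentation ideal of $\Zl[[\Pi_\ell]]$. For $\gamma\in\Gamma_\ell$, the map $\varphi$ preserves $\Zl[[\Pi_\ell]]\gamma$ and acts on $\mathfrak i^k\gamma/\mathfrak i^{k+1}\gamma$ as $t^k$. Thus
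\[D_k(\gamma):=(\varphi-1)(\varphi-t)\cdots(\varphi-t^{k-1})(\gamma)\in\mathfrak i^k\gamma,\]
and $\rho(D_k(\gamma))\in\ell^{ak}\fA\rho(\gamma)$. Consider the series
\[\rho_T(\gamma):=\sum_{k\geq0}\rho(D_k(\gamma))\prod_{j=0}^{k-1}\frac{T-t^j}{t^k-t^j}\]
in a variable $T$. If $k':=\lfloor k/(\ell-1)\rfloor$, then the $k$-th denominator has valuation
\[k'+v_\ell(k'!)\leq\frac{k\ell}{(\ell-1)^2}\leq\frac{3k}4 .\]
So the series converges in the Tate algebra of the closed unit disc, and its terms with $k\geq1$ have coefficients in $\ell^a\fA\rho(\gamma)$.

For every integer $i\geq0$, the Gaussian binomial identity
\[U^i=\sum_k\prod_{j<k}\frac{(t^i-t^j)(U-t^j)}{t^k-t^j}\]
gives $\rho_{t^i}(\gamma)=\rho(\varphi^i(\gamma))$. Hence the relations $\rho_T(\gamma\gamma')=\rho_T(\gamma)\rho_T(\gamma')$ and $\rho_T(\varphi(\gamma))=\rho_{tT}(\gamma)$ hold at infinitely many points of the disc. By Strassmann's theorem they hold identically. Setting $T=0$, we obtain a $\Ql$-linear action $\rho_0$ of $\Gamma_\ell$, continuous on $\Pi_\ell$, such that
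\[\rho_0\circ\varphi=\rho_0,\qquad\rho_0(\gamma)\in(1+\ell^a\fA)\rho(\gamma).\]
Since $t-1$ is a unit, the elements $\varphi(\pi)\pi^{-1}$ generate the Frattini quotient of $\Pi_\ell$. So $\rho_0$ is trivial on $\Pi_\ell$, and it is an action of $\widehat N$. It agrees with $\rho$ on elements lifted using the constant path, because these are fixed by $\varphi$.

Finally, $\rho_0(F)\in1+\ell^a\fA$ because $\widetilde F$ acts trivially. As $f_\ell$ divides $\ell^{a-1}$, the operator $R:=\exp(\log\rho_0(F)/2f)$ is defined over $\Ql$ and lies in $1+\ell\fA$. It commutes with $\rho_0(\widehat N)$, since $F$ is central in $\widehat N$. The action $\xi\mapsto R^{-\deg\xi}\rho_0(\xi)$ is trivial on $F$, so it factors through $N$. On $L$, and on the lifts of $\cen_X(G)$ that act trivially on $\bG$, the degree is zero and this action agrees with $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
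We use the action of Proposition \ref{prop:action}. It commutes with $X_\bK$, and $n\in N$ maps $j\cV_K$ onto $jn\cV_K$. In particular $N_J$ acts on $\cV_J$.

The resulting homomorphism $\fO_K\to\fA$ is congruent to $\iota$ modulo $\ell$, so it is an isomorphism. By Proposition \ref{prop:order}, this gives (i) for $J=K$. In general,
\[\End_J(\cV_J)=\bigoplus_{j\in J/K}\Hom_K(\cV_K,j\cV_K).\]
By Corollary \ref{cor:series}, a summand vanishes unless $jK=nK$ for some $n\in N_J$. In that case it is the product of $\End_K(\cV_K)$ with the operator $n$. This proves (i). As the action preserves degrees, it also follows that each irreducible constituent of $\cV_J$ occurs in a single cohomological degree.

By Lemma \ref{lem:congruence}, the form $s'(z\,\cdot\,)$ is integral on $\fA\gamma$. Together with Proposition \ref{prop:action}, the same lemma therefore gives
\begin{equation}\label{eq:final}
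s'(zb)\equiv s(z_Zb)\pmod\ell\qquad(b\in\fO_J,\ z\in\zen(\cO J)).
\end{equation}
Take $z=1$. Since $s$ is symmetrising and $s'$ is a trace, there is a central element $c\in1+\ell\fO_J$ with $s'(b)=s(cb)$. Thus $\tau(b)=\tau_0(cb)$ on $\KK N_J\varepsilon$. Evaluating at the central idempotent of $\psi$, we get
\[\pm\frac{\chi(1)\psi(1)}{|J|}=\omega_\psi(c)\frac{\psi(1)^2}{|N_J|},\]
where the central character $\omega_\psi$ satisfies $\omega_\psi(c)\equiv1\pmod\ell$. This is (ii).

A general $z$ acts on $\KK\otimes\cV_J$ as a central element $z'$ of $\KK N_J\varepsilon$, with $\omega_\psi(z')=\omega_\chi(z)$. By \eqref{eq:final} we have $cz'\in z_Z\varepsilon+\ell\fO_J$, and so $\omega_\chi(z)\equiv\omega_\psi(z_Z)\pmod\ell$. Since $N_J=\nor_J(Z)$ by Lemma \ref{lem:centraliser}, part (iii) follows from \cite[Theorem 4.14]{Nav98}.
\end{proof}

\section{Dade's Conjecture and the Galois--McKay Conjecture}\label{sec:conjectures}

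\subsection{Character triples}

We keep the notation of Section \ref{sec:normaliser}. For $n\in N$, the map $v\mapsto nvn^{-1}$ sends $\cV_J$ to $\cV_{{}^nJ}$. So the bijections $\Omega_J$ commute with conjugation by $N$. They also commute with $\Gal(\Qlb/\Ql)$, because the bimodules are defined over $\Ql$.

\begin{lem}\label{lem:triples}
Let $K\leq J\leq G$ and $J\unlhd J_1\leq X_\bK$, and let $\chi=\Omega_J(\psi)$. Then $(J_1)_\chi=J(N_{J_1})_\psi$. If $\cP$ is a projective representation of $(N_{J_1})_\psi$ associated with $\psi$, then
\[\cP'(jn)(v\otimes w):=jnvn^{-1}\otimes\cP(n)w\qquad(j\in J,\ n\in(N_{J_1})_\psi)\]
defines a projective representation of $(J_1)_\chi$ associated with $\chi$. The factor sets of $\cP$ and $\cP'$ agree, and each $c\in\cen_X(G)\cap J_1$ acts by the same scalar in both. For $J\leq J'\leq(J_1)_\chi$, the induced bijection $\Irr(N_{J'}\mid\psi)\to\Irr(J'\mid\chi)$ is the restriction of $\Omega_{J'}$.
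\end{lem}

\begin{proof}
The first claim follows from Corollary \ref{cor:series} and the equivariance of $\Omega_J$. The formula for $\cP'$ is compatible with the tensor product over $N_J$, and for $n\in N_J$ it gives the left action of $n$. So it is well defined, and it has the factor set of $\cP$. By Proposition \ref{prop:action} we have $cvc^{-1}=v$ for $v\in\cV_J$, which gives the claim on scalars. Finally, $J'=JN_{J'}$, and so $\cV_{J'}=\cV_J\otimes_{N_J}\Ql N_{J'}$. Hence $\Omega_{J'}$ sends $\mathcal Q\otimes\cP$ to $\mathcal Q\otimes\cP'$ whenever $\mathcal Q$ is an irreducible projective representation of $N_{J'}/N_J\simeq J'/J$ with the inverse factor set.
\end{proof}

\subsection{The Character Triple Conjecture}

Let $B$ be a block of $G$ with non-trivial defect and let $d\geq0$. Consider the pairs $(\sigma,\vartheta)$, where $\sigma$ is a chain of $\ell$-subgroups starting with $1$ and $\vartheta\in\Irr(G_\sigma)$ has defect $d$ and satisfies $\bl(\vartheta)^G=B$. The Character Triple Conjecture \cite[Conjecture 6.3]{Spa17} asks for an $X_B$-equivariant bijection between the $G$-orbits of such pairs of even length and those of odd length. Corresponding pairs must give $G$-block isomorphic character triples $(X_{\sigma,\vartheta},G_\sigma,\vartheta)$.

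By \cite[Definition 3.6 and Remark 3.7]{Spa17}, two triples $(H_i,H_i\cap G,\vartheta_i)$ with $GH_1=GH_2=:H$ are $G$-block isomorphic if the following hold.
\begin{enumerate}[label=(\alph*)]
\item Each $H_i$ contains the centraliser in $H$ of a defect group of $\bl(\vartheta_i)$.
\item There are associated projective representations with the same factor set on $H/G$ and the same scalars on $\cen_H(G)$.
\item For $G\leq H'\leq H$, the characters of $H'\cap H_1$ and $H'\cap H_2$ that correspond under these projective representations lie in blocks inducing the same block of $H'$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By \cite[Theorem 4.6 and Proposition 4.11]{Ros23}, we may replace the chains of $\ell$-subgroups by the chains $\sigma=\{\bG=\bK_0>\dots>\bK_k\}$ of $e$-split Levi subgroups. The bijections used there change only the chain and not the character, so they commute with the Galois action.

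Apply Theorem \ref{thm:C} to a set of representatives for the $X$-orbits of pairs $\bL<\bK$, and transport the bijections $\Omega_J$ to all pairs by conjugation. This is unambiguous, because they commute with $N$.

Call a pair $(\sigma,\vartheta)$ cuspidal if $\vartheta$ lies above cuspidal characters of the last term of $\sigma$. Let $(\rho,\psi)$ be a cuspidal pair with $\rho\neq\{\bG\}$. Write $\rho=\sigma\cup\{\bL\}$, where $\bL$ is the last term of $\rho$, and let $\bK$ be the last term of $\sigma$. Then $K\leq G_\sigma\unlhd X_\sigma\leq X_\bK$ and $G_\rho=N_{G_\sigma}$. So we can define
\[(\rho,\psi)\longmapsto(\sigma,\chi),\qquad\chi:=\Omega_{G_\sigma}(\psi).\]
This map changes the parity of the length and commutes with $X$ and $\Gal(\Qlb/\Ql)$. By Theorem \ref{thm:C} it preserves the defect and the induced block of $G$. By Corollary \ref{cor:series} and Theorem \ref{thm:C}(i), it induces a bijection from the $G$-orbits of cuspidal pairs with $\rho\neq\{\bG\}$ to the $G$-orbits of non-cuspidal pairs.

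We check conditions (a)--(c). A defect group of a block of $G_\sigma$ contains the normal $\ell$-subgroups $\zen(\bK_i)^F_\ell$, whose connected centralisers are the $\bK_i$. So its centraliser in $X$ stabilises $\sigma$. Since $GX_{\sigma,\chi}\cap X_\sigma=X_{\sigma,\chi}$, this gives (a) for $\sigma$, and the same argument applies to $\rho$. Lemma \ref{lem:triples}, with $J=G_\sigma$ and $J_1=X_\sigma$, shows that $GX_{\sigma,\chi}=GX_{\rho,\psi}$ and gives (b). Block induction from chain stabilisers is defined by \cite[Lemma 3.2]{KR89}. So (c) follows from the last part of Lemma \ref{lem:triples}, Theorem \ref{thm:C}(iii) and transitivity of block induction.

The only pairs left unmatched are the $(\{\bG\},\chi)$ with $\chi$ cuspidal. We show that such a $\chi$ has defect zero, so that it does not lie in $B$. Let $g\in G$ have semisimple part $g_s$ and non-trivial $\ell$-part $t$. As shown in the proof of \cite[Theorem 2.2]{Ros23}, the $e$-split Levi subgroup $\bM:=\cen_\bG(\zen^\circ(\cen_\bG^\circ(t))_{\Phi_e})$ is proper. It contains $\cen_\bG^\circ(g_s)$, and hence $g$. The character formula for Lusztig restriction \cite[Section 10.1]{DM20}, applied with a periodic parabolic subgroup, gives $\chi(g)={}^*R_\bM^\bG(\chi)(g)=0$. Thus $\chi$ vanishes on all $\ell$-singular elements and has defect zero.

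This proves the Character Triple Conjecture. When $G$ is the universal covering group of $G/\zen(G)$, the inductive condition for Dade's Conjecture follows by passing to central $\ell'$-quotients, as in the proof of \cite[Theorem F]{Ros23}.
\end{proof}

\subsection{The inductive Galois--McKay condition}

Let $R$ be a Sylow $\ell$-subgroup of $G$. The condition of \cite[Definitions 1.5 and 3.1]{NSV20} asks for an $\Aut(G)_R$-stable proper subgroup containing $\nor_G(R)$, and for a bijection between its irreducible characters of $\ell'$-degree and those of $G$. The bijection must commute with $\Aut(G)_R\times\Gal(\Qlb/\Ql)$. Corresponding characters must have associated projective representations $\cP$ and $\cP'$ satisfying (b) above. Finally, if $\alpha\in\Aut(G)_R\times\Gal(\Qlb/\Ql)$ fixes the two characters and $\cP^\alpha$ is similar to $\mu\cP$ for a scalar function $\mu$, then $\cP'^\alpha$ must be similar to $\mu\cP'$.

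\begin{proof}[Proof of Theorem \ref{thm:B}]
By \cite[Theorem 5.14]{Mal07}, there is a Sylow $\Phi_e$-torus $\bS$ with $\nor_G(R)\leq\nor_G(\bS)$. By Sylow's theorem and the conjugacy of Sylow $\Phi_e$-tori, $\bS$ is the only such torus normalised by $R$. So $\Aut(G)_R$ stabilises $\bS$. Apply Theorem \ref{thm:C} with $\bK=\bG$ and the minimal $e$-split Levi subgroup $\bL=\cen_\bG(\bS)$. Then $N_G=\nor_G(\bS)$, and $\varepsilon=1$.

Let $\chi\in\Irr(G)$ have $\ell'$-degree, and take $z=\sum_g\chi(g^{-1})g$ and $\gamma=1$ in Lemma \ref{lem:smith}. We find that the multiplicity of $\chi$ in $\sum_i(-1)^iH_c^i(Y)$ is congruent to $\chi(1)$ modulo $\ell$. So $\chi$ lies in the image of $\Omega_G$. Since $\Omega_G$ preserves defects and $N_G$ contains $R$, it restricts to an equivariant bijection between the characters of $\ell'$-degree.

Choose $\cP$ with values in $\mathbb Q^{\rm ab}$ and with a factor set consisting of roots of unity. Lemma \ref{lem:triples}, with $J=G$ and $J_1=G\rtimes\Aut(G)_R$, gives a projective representation $\cP'$ satisfying (b). It has the same factor set, so it too can be realised over $\mathbb Q^{\rm ab}$. The construction $\cP\mapsto\cP'$ commutes with multiplication by scalar functions and with conjugation by $N$. It commutes with $\Gal(\Qlb/\Ql)$ because the action of Proposition \ref{prop:action} is defined over $\Ql$. This gives the last requirement.
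\end{proof}

\end{document}
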